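\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Instability under a generic force]{Modulational instability of all periodic steady Navier--Stokes flows under a generic force}
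\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Navier--Stokes equations in three dimensions, driven by a smooth, steady, and spatially periodic force. We prove that for a generic force, every periodic steady flow of zero mean is unstable to long wavelength perturbations. This holds at every viscosity, however large, and for flows of every period, including those which break the periodicity of the force. The instability is the anisotropic kinetic alpha effect, and a topological obstruction makes it typical. To reach flows of long period, we show that an analytic degeneracy which changes of the force cannot remove must also survive stresses that depend on the velocity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1959, Kolmogorov proposed to study the loss of laminar motion by means of
\begin{equation}\label{E:NS}
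\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \dv u=0,
\end{equation}
where the force $f$ is steady and periodic in space; see \cite{AM, Arnold}. He expected that stable steady flows would give way to a turbulent regime as the viscosity $\nu$ decreases. Meshalkin and Sinai \cite{MS} proved that the sinusoidal shear flow is unstable to long waves when $\nu$ is small. Recently Colombo, Dolce, Montalto and Ventura \cite{CDMV} extended this to every periodic shear profile in the plane, confirming a prediction of Yudovich.

These theorems concern one explicit and very symmetric solution, above a threshold of the Reynolds number. They say nothing of the other steady flows which the same force sustains. We ask whether a typical periodic force has \emph{any} stable periodic steady flow in an unbounded fluid, at \emph{any} viscosity.

\subsection*{The anisotropic kinetic alpha effect}

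Frisch, She and Sulem \cite{FSS} discovered, by a formal multiscale expansion, a long wave instability which needs no threshold. A uniform stream $V$ changes the mean Reynolds stress of a periodic flow by $\Gamma V$, to the linear order. A slowly varying stream then obeys
\begin{equation}\label{E:AKA}
\partial_tV+\dv(\Gamma V)+\nabla p=0,\qquad \dv V=0,
\end{equation}
and it grows if \eqref{E:AKA} fails to be hyperbolic. They gave an example with a time dependent force at small Reynolds number. Floquet computations in \cite{CAB} support the prediction, and \cite{Zheligovsky} develops such expansions for general periodic states.

The tensor $\Gamma$ vanishes for parity invariant flows, where eddy viscosity takes over; see \cite{DF}. Otherwise it is known explicitly in few cases, and it is not clear that it produces growth. For the analogous alpha effect in the induction equation, Roberts \cite{Roberts} showed that almost all periodic motions are dynamos at almost all resistivities. There the flow is prescribed. Here it must be found from a nonlinear equation, which may have many solutions and bifurcations.

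\subsection*{Absence of stable steady flows}

Theorem~\ref{thm:main} answers the question in the negative. It states that \emph{for a residual set of smooth periodic forces in $\R^3$, and for every $\nu>0$, every spatially periodic steady solution of \eqref{E:NS} with zero mean has exponentially growing Bloch modes of arbitrarily long wavelength.} The same holds for any other prescribed mean velocity. Corollary~\ref{cor:nonlinear} deduces nonlinear instability in large periodic boxes.

No viscosity is excepted, not even one at which a branch of steady flows turns around. For large $\nu$, there is a unique steady flow with zero mean and the period of the force, and it is stable to perturbations of the same period. The theorem applies to it nonetheless. It also applies to the flows of longer period which may branch off, so that no sequence of steady bifurcations ends in a stable periodic flow. To the best of our knowledge, no earlier theorem gives generic long wave instability for \eqref{E:NS}, even among flows with the period of the force.

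Some forces must be excepted, for instance $f=0$. We make no claim about Kolmogorov's problem on a torus of fixed size, nor about flows which are unsteady or not periodic.

\subsection*{Comparison with transversality arguments}

In Section~\ref{sec:MI}, we reduce the Bloch spectrum near the origin to a determinant of order two or three, and we derive an instability index. The tensors for which \eqref{E:AKA} is hyperbolic turn out to have codimension at least two. The reason is topological, and it is akin to the theorem of Lax \cite{Lax} on multiple characteristics in three dimensions. In the plane, \eqref{E:AKA} is always hyperbolic.

It remains to show that the index can be moved by changing the force. Foias and Temam \cite{FT} proved by the Sard--Smale theorem that steady flows are generically nondegenerate in a fixed domain. That argument varies the force freely over the period cell of the solution. When the cell of the solution is larger than that of the force, all translates of the solution feel the same change of the force, and their responses might cancel.

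A stress which depends on the velocity can tell the translates apart. This device is familiar when the nonlinearity of an equation is at one's disposal; see \cite{BJR}, for instance. It is not at our disposal. But in Section~\ref{sec:transfer} we prove that rapidly oscillating forces imitate all such stresses, as far as analytic identities are concerned. The idea of enlarging a class of perturbations by fast oscillation is borrowed from control theory, where Agrachev and Sarychev \cite{AS} applied it to \eqref{E:NS} with oscillations in time. Section~\ref{sec:generic} completes the proof, and Appendix~\ref{sec:probes} contains the high frequency calculations.

\subsection*{Notation}

Let $\Lambda_0=(2\pi\Z)^3$ and $\T=\R^3/\Lambda_0$. Let $\cF$ be the Fr\'echet space of smooth, real, divergence free vector fields on $\T$ with zero mean. For a sublattice $\Lambda\subset\Lambda_0$ of finite index, let $\T_\Lambda=\R^3/\Lambda$. We write $\av{\cdot}$ for the mean over $\T_\Lambda$, $P$ for the Leray projection, and $P_k$ for the orthogonal projection of $\R^3$ onto $k^\perp$.

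Let $a\odot b=a\otimes b+b\otimes a$. Let $\Sy$ be the space of real, symmetric, traceless $3\times3$ matrices. A multiple of the identity may be absorbed in the pressure, and we replace a symmetric matrix by its traceless part without comment. Let $\GG=\mathrm{Hom}(\R^3,\Sy)$, which has dimension $15$. Products and transposes are extended bilinearly to complex values. We write $Sz$ for the symmetric part of $\nabla z$.

A function on an open set of a complex Fr\'echet space is \emph{holomorphic} if it is continuous, and holomorphic on each finite dimensional affine subspace. It is \emph{real} if it takes real values at real points.

\section{Periodic steady flows}\label{sec:steady}

We replace $u$ by $\nu u$ and $t$ by $t/\nu$. The viscosity becomes one and the force becomes $\kappa f$, where
\[
\kappa=\nu^{-2}.
\]
A mean velocity $U$ becomes $\sqrt\kappa\,U$. We write $f=-P\dv F$ for $F\in C^\infty(\T,\Sy)$. The map $F\mapsto f$ is onto $\cF$, and $f\mapsto-2S\Delta^{-1}f$ is a continuous right inverse.

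\subsection{Velocity dependent stresses}

Let $\Lambda\subset\Lambda_0$ have finite index $J$, and let $d=2J$. Let $\cR$ be the ring of smooth complex functions $\chi(x,\kappa)$ on $\T\times\{\operatorname{Re}\kappa>0\}$ which are holomorphic in $\kappa$. Let $\cS_j$ consist of the polynomials $\sigma(x,\kappa,u)$ of degree at most $j$ in $u\in\CC^3$, with coefficients in $\cR\otimes\Sy$. Then
\[
\cS:=\cS_d
\]
is a separable Fr\'echet space. An element is real if it is real for real $\kappa$ and $u$. Note that its coefficients have the period of the force.

We seek divergence free fields $u$ on $\T_\Lambda$ which solve
\begin{equation}\label{E:steady}
-\Delta u+P\dv\Sigma=0,\qquad\text{where}\quad \Sigma=u\otimes u+\sigma(x,\kappa,u).
\end{equation}
The steady Navier--Stokes equations correspond to $\sigma$ in the real subspace
\[
\cE=\{\kappa F: F\in C^\infty(\T,\Sy)\}\subset\cS_0.
\]

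\subsection{The linearized operator}\label{ss:L}

Linearizing \eqref{E:steady} about a real solution, we arrive at
\[
Lv=-\Delta v+P\dv(Bv),\qquad\text{where}\quad Bv=u\odot v+\partial_u\sigma[v].
\]
It takes divergence free fields to divergence free fields of zero mean. Its restriction $L_0$ to fields of zero mean is Fredholm of index zero from $H^2$ to $L^2$.

We call $u$ \emph{nondegenerate} if $L_0$ is invertible. In that case, for each $V\in\R^3$ there is exactly one $v_V$ with $Lv_V=0$ and $\av{v_V}=V$. The tensor $\Gamma\in\GG$ in \eqref{E:AKA} is defined by
\begin{equation}\label{def:Gamma}
\Gamma V=\av{Bv_V}.
\end{equation}
If the kernel of $L_0$ is spanned by one function $\phi$, and the kernel of its transpose by $z$, then we define instead
\begin{equation}\label{def:El}
E=\av{B\phi}\in\Sy\quad\text{and}\quad \ell\cdot V=\av{z\cdot LV}\quad\text{for $V\in\R^3$}.
\end{equation}
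Note that $V$ is the mean of a solution of $Lv=0$ if and only if $\ell\cdot V=0$.

\subsection{Reduction to finite dimensions}\label{ss:LS}

Fix a real solution of \eqref{E:steady}. Let $Q$ be the projection onto the Fourier modes with wave number greater than $R$. We write
\[
u=V+a+w,
\]
where $V$ is constant, $w=Qu$, and $a$ lies in the finite dimensional space of the remaining divergence free modes. If $R$ is large, then $\av{v\cdot Lv}\geq\frac12\av{|\nabla v|^2}$ for real, divergence free $v=Qv$. Hence $QL$ is invertible on such fields.

By the implicit function theorem in $H^2$, the equation $-\Delta w+QP\dv\Sigma=0$ has a locally unique solution $w(\sigma,\kappa,V,a)$ near the given one, and it is real and holomorphic. By elliptic regularity, $w$ is bounded in $C^\infty$ when its arguments range over a compact set. Let
\begin{equation}\label{def:gr}
g(\sigma,\kappa,V,a)=-\Delta a+(1-Q)P\dv\Sigma\quad\text{and}\quad r(\sigma,\kappa,V,a)=\av{\Sigma}.
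\end{equation}
The nearby solutions of \eqref{E:steady} are the zeros of $g$. We define
\begin{equation}\label{def:DN}
D=\det\partial_ag\quad\text{and}\quad N=D\,\partial_Vr-(\partial_ar)\adj(\partial_ag)(\partial_Vg),
\end{equation}
where $\adj$ means the adjugate matrix.

\begin{lemma}[The reduced tensor]\label{lem:DN}
At a real zero of $g$, the solution is nondegenerate if and only if $D\neq0$, and then $N=D\Gamma$. If $D=0$, then $N\neq0$ if and only if $\dim\ker L_0=1$, $E\neq0$, and $\ell\neq0$.
\end{lemma}

\begin{proof}
The solutions of $QLv=0$ are the derivatives $v=(\partial_Vu)\dot V+(\partial_au)\dot a$. For them,
\[
\av v=\dot V,\qquad Lv=(\partial_Vg)\dot V+(\partial_ag)\dot a,\qquad \av{Bv}=(\partial_Vr)\dot V+(\partial_ar)\dot a.
\]
Hence $\ker L_0$ is isomorphic to $\ker\partial_ag$, and the first assertion follows.

If the kernel has dimension at least two, then the adjugate vanishes. If it has dimension one, then the adjugate is $\dot a\otimes b$, where $\dot a$ and $b$ span the kernel and the cokernel of $\partial_ag$. Moreover, $(\partial_ar)\dot a$ is a nonzero multiple of $E$, and $b\cdot\partial_Vg$ vanishes if and only if $\ell$ does.
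\end{proof}

\section{Modulational instability}\label{sec:MI}

Throughout the section, $u$ is a real solution of \eqref{E:steady} on $\T_\Lambda$ for some $\sigma\in\cE$. We take the neutral modes from variations of the family of solutions, project the Bloch problem onto them, and read an index from the reduced determinant. This procedure is standard for wave trains of dispersive equations; see \cite{HP}, for instance.

\subsection{Bloch modes}

A \emph{Bloch mode} is a nonzero solution $e^{\lambda t+i\xi\cdot x}\varphi(x)$ of the linearized Navier--Stokes equations, where $\xi\in\R^3$ and $\varphi$ is $\Lambda$-periodic. We call $u$ \emph{modulationally unstable} if there is a unit vector $n$ such that, for all small $\epsilon>0$, a Bloch mode exists with $\xi=\epsilon n$ and $\operatorname{Re}\lambda>0$.

Let $\xi=\epsilon n$, and write $\varphi=V+\psi$, where $\av\psi=0$. Incompressibility requires $V\cdot n=0$. The equations for the mean and for the rest are
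\begin{gather}
(\lambda+\epsilon^2)V+i\epsilon P_n\big(\av{B(V+\psi)}n\big)=0,\label{E:mean}\\
\lambda\psi-(\nabla+i\xi)^2\psi+\Pi_\xi(\nabla+i\xi)\cdot\big(B(V+\psi)\big)=0.\label{E:rest}
\end{gather}
Here $\Pi_\xi$ removes the mean, and it acts as $P_{k+\xi}$ on the Fourier mode with wave vector $k\neq0$. It depends analytically on $\xi$ near zero.

We allow $\psi$ to be any $H^2$ field of zero mean. Indeed, applying $1-\Pi_\xi$ to \eqref{E:rest} shows that $(\nabla+i\xi)\cdot\psi=0$ when $\lambda$ and $\xi$ are small. At $\lambda=0$ and $\xi=0$, the operator acting on $\psi$ is triangular with respect to the Helmholtz decomposition, with diagonal blocks $L_0$ and $-\Delta$. In particular, it has the same kernel as $L_0$.

\subsection{Nondegenerate flows}\label{ss:nondeg}

If $u$ is nondegenerate, then \eqref{E:rest} determines $\psi$, linearly in $V$ and analytically in $(\lambda,\xi)$. At the origin, $V+\psi=v_V$. Let
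\begin{equation}\label{def:M}
M(n)V=P_n\big((\Gamma V)n\big)\qquad\text{for $V\in n^\perp$}.
\end{equation}
Substituting $\lambda=-i\epsilon\zeta$ into \eqref{E:mean}, we find that a Bloch mode exists if
\[
\det\big(M(n)-\zeta+O(\epsilon)\big)=0.
\]
The error is holomorphic in $\zeta$, and it is uniform for $\zeta$ bounded.

Suppose that the real $2\times2$ matrix $M(n)$ has a nonreal eigenvalue. Then it has one with positive imaginary part, and Rouch\'e's theorem gives a root $\zeta$ nearby. Since $\operatorname{Re}\lambda=\epsilon\operatorname{Im}\zeta$, the flow is modulationally unstable.

\subsection{Degenerate flows}\label{ss:deg}

Suppose that $\ker L_0$ is spanned by $\phi$, and that $E\neq0$ and $\ell\neq0$. We claim that
\[
q:=\ell\cdot P_n(En)\neq0\qquad\text{for some unit vector $n$}.
\]
Otherwise $\ell\cdot En=(\ell\cdot n)(n\cdot En)$ for all $n$. Taking $n\perp\ell$ shows that $\ell$ is an eigenvector of $E$. The same identity then shows that $n\cdot En$ is constant on the sphere. Since $E$ is traceless, $E=0$, a contradiction.

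Fix such an $n$. We write $\psi=c\phi+\psi'$, where $\av{\phi\cdot\psi'}=0$, and we solve \eqref{E:rest} for $\psi'$ modulo the cokernel. What remains of \eqref{E:mean} and \eqref{E:rest} is
\[
\begin{pmatrix}
\lambda+O(\epsilon)& i\epsilon\big(P_n(En)+O(|\lambda|+\epsilon)\big)\\
\ell^T+O(|\lambda|+\epsilon)&\delta(\lambda)+O(\epsilon)
\end{pmatrix}
\begin{pmatrix}V\\ c\end{pmatrix}=0,
\]
where $\delta$ is real and holomorphic, and $\delta(0)=0$. Since the spectrum for $\xi=0$ is discrete, $\delta(\lambda)=\delta_0\lambda^j+O(\lambda^{j+1})$ for some $j\geq1$ and some real $\delta_0\neq0$. The determinant is
\[
\delta_0\lambda^{j+2}-iq\epsilon\lambda+O\big(|\lambda|^{j+3}+\epsilon|\lambda|^2+\epsilon^2\big).
\]

We substitute $\lambda=\epsilon^{1/(j+1)}\zeta$ and divide by $\epsilon^{(j+2)/(j+1)}$. The result converges, locally uniformly, to $\zeta(\delta_0\zeta^{j+1}-iq)$. If $j=1$, then the nonzero roots are opposite and have imaginary squares. If $j\geq2$, then they are the vertices of a regular polygon centered at the origin. In either case one of them has positive real part, and $u$ is modulationally unstable.

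\subsection{Hyperbolic tensors}

Let $\cH$ consist of all $\Gamma\in\GG$ such that $M(n)$ in \eqref{def:M} has real eigenvalues for every unit vector $n$. It is semialgebraic, and it is invariant under multiplication by real numbers.

\begin{lemma}[Scarcity of hyperbolic tensors]\label{lem:H}
The dimension of $\cH$ is at most $13$.
\end{lemma}

\begin{proof}
Let $s(n)$ be the symmetric traceless part of $M(n)$. It is a section of the bundle of symmetric traceless endomorphisms of $TS^2$. As a complex line bundle, this is the square of $TS^2$, so its Euler number is $4$. Two nondegenerate zeros cannot account for that. Hence $s$ has a degenerate zero, or it has two linearly independent zeros.

Let $\Gamma\in\cH$. At a zero of $s$, the antisymmetric part of $M$ must vanish, since the eigenvalues are real. Thus $M(n)$ is scalar there. Equivalently, $\Gamma$ is orthogonal to the three dimensional space
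\[
Y(n)=\{V\mapsto(XV)\odot n:\ X=P_nXP_n,\ \operatorname{tr}X=0\}\subset\GG.
\]

Consider first a degenerate zero $n$. The Jacobian determinant of $s$ at $n$ is a polynomial on the $12$ dimensional space $Y(n)^\perp$, and we claim that it is not identically zero. By a rotation, we may take $n=(0,0,1)$. Let
\[
\Gamma V=\begin{pmatrix}V_1&-V_2&0\\-V_2&-V_1&0\\0&0&0\end{pmatrix}.
\]
Then $(\Gamma V)n'=(\Gamma n')V$, whence $M(n')=P_{n'}(\Gamma n')P_{n'}$ for every $n'$. This vanishes at $n$, and $s$ has a nondegenerate zero there. Therefore the pairs $(n,\Gamma)$ of the first kind form a set of dimension at most $2+11$.

Consider next two independent zeros $n_1$ and $n_2$. An element of $Y(n_1)\cap Y(n_2)$ satisfies $(X_1V)\odot n_1=(X_2V)\odot n_2$ for all $V$. By the unique factorization of quadratic forms,
\[
X_1V=c(V)n_2\quad\text{and}\quad X_2V=c(V)n_1
\]
for a linear form $c$, which must vanish at $n_1$ and $n_2$. Moreover, $c=0$ unless $n_1\perp n_2$. Hence $Y(n_1)+Y(n_2)$ has dimension $6$ for nonorthogonal pairs, and at least $5$ for orthogonal pairs. The triples $(n_1,n_2,\Gamma)$ thus form sets of dimension at most $4+9$ and $3+10$, respectively.

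A projection does not increase the dimension of a semialgebraic set, and the lemma follows.
\end{proof}

\subsection{Instability index}

The Zariski closure $\overline\cH$ has the same dimension as $\cH$; see \cite[Section~2.8]{BCR}. It is likewise invariant under multiplication by real numbers. Let $\Phi$ be a real polynomial on $\GG$ whose real zero set is $\overline\cH$. Lemma~\ref{lem:DN} and Sections~\ref{ss:nondeg} and \ref{ss:deg} yield the following.

\begin{theorem}[Instability index]\label{thm:index}
A periodic steady flow is modulationally unstable, unless one of the following holds:
\begin{itemize}
\item[(S1)] $D\neq0$ and $\Phi(N)=0$;
\item[(S2)] $D=0$ and $N=0$.
\end{itemize}
\end{theorem}

One expects each alternative to amount to at least two conditions, which the single parameter $\kappa$ cannot meet. The next two sections justify this.

\section{From forces to velocity dependent stresses}\label{sec:transfer}

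We show that a function built from $g$ and $r$ vanishes on $\cS$ if it vanishes on $\cE$. The reason is that a mixed derivative in rapidly oscillating directions converges to a first derivative in a new direction.

\subsection{Probes}

Let $e_1,e_2,e_3$ be an orthonormal basis with rational entries. Such bases are dense among orthonormal bases. We write $x_j=e_j\cdot x$ and $u_j=e_j\cdot u$, and we let $\mu\to\infty$ through the integers for which $\mu e_j\in\Z^3$ for all $j$. For a unit vector $e$ and $\alpha,\beta\in\cS$, let
\begin{equation}\label{def:bracket}
\{\alpha,\beta\}_e=\partial_u\alpha[P_e(\beta e)]-\partial_u\beta[P_e(\alpha e)].
\end{equation}

A \emph{probe} consists of a subspace $\cW\subset\cS$, \emph{inputs} $\tau_1,\dots,\tau_m\in\cS$ which depend on $\mu$, an \emph{output} $\rho\in\cS$ which does not, and a \emph{remainder} $\rho'\in\cS$ which depends on $\mu$ and, affinely, on $\sigma\in\cW$. We use four kinds, where $\chi,\chi'\in\cR$ and the basis are arbitrary.

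\begin{itemize}
\item[(P0)] $\cW=\cS_0$, $\rho'=0$, and
\[
\tau_1=\mu\chi e^{i\mu x_1}e_1\odot e_2,\quad \tau_2=\mu\chi'e^{-i\mu x_1}e_1\odot e_2,\quad \rho=\chi\chi'\,e_2\odot e_2.
\]
\item[(P1)] $\cW=\cS_1$, $\rho'\in\cS_0$, and
\begin{gather*}
\tau_1=i\mu e^{i\mu x_1}e_1\odot e_2,\qquad \tau_2=i\mu e^{i\mu x_2}e_1\odot e_2,\\
\tau_3=-i\mu^3\chi e^{-i\mu(x_1+x_2)}(e_1+e_2)\odot e_3,\qquad
\rho=\tfrac12\chi\,(u_1-u_2)(e_1-e_2)\odot e_3.
\end{gather*}
\item[(P2)] $\cW=\cS_1+\cR\,u_3^2\,e_2\odot e_2$, $\rho'\in\cS_1$, and
\[
\tau_1=\mu\chi u_3e^{i\mu x_1}e_1\odot e_2,\quad \tau_2=\mu u_3e^{-i\mu x_1}e_1\odot e_2,\quad \rho=\chi u_3^2\,e_2\odot e_2.
\]
\item[(P3)] $\cW=\cS$, $\rho'=0$, and
\[
\tau_1=\mu e^{i\mu x_1}\alpha,\quad \tau_2=e^{-i\mu x_1}\beta,\quad \rho=i\{\alpha,\beta\}_{e_1},
\]
where $\alpha,\beta\in\cS$ and the sum of their degrees in $u$ is at most $d+1$.
\end{itemize}
The remainders in (P1) and (P2) are specified in Appendix~\ref{sec:probes}. Only the spaces to which they belong will matter.

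\subsection{Admissible functions}

We write $\partial_\tau$ for the derivative with respect to $\sigma$ in the direction $\tau$. For a probe and $I\subset\{1,\dots,m\}$, let $\partial_I=\prod_{j\in I}\partial_{\tau_j}$.

Let $h(\sigma,y)$ be holomorphic on an open set $\Omega\subset\cS\times\CC^q$, $q\geq0$, with values in a finite dimensional space. We call $h$ \emph{admissible} if, for every probe,
\begin{gather}
\partial_Ih=O(\mu^{-\infty})\qquad\text{for each nonempty proper subset $I$},\label{E:adm1}\\
\partial_{\tau_1}\cdots\partial_{\tau_m}h-\partial_{\rho+\rho'(\sigma)}h\to0,\label{E:adm2}
\end{gather}
uniformly on compact subsets of $\Omega\cap(\cW\times\CC^q)$. Taking $\beta=0$ in (P3), we note for later use that
\begin{equation}\label{E:decay}
\partial_{e^{i\mu x_1}\alpha}h=O(\mu^{-\infty})\qquad\text{for any $\alpha\in\cS$, at any point of $\Omega$}.
\end{equation}

\begin{lemma}[Response to probes]\label{lem:probes}
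The functions $g$ and $r$ in \eqref{def:gr} are admissible, where $y=(\kappa,V,a)$.
\end{lemma}

The proof is in Appendix~\ref{sec:probes}.

\begin{lemma}[Closure properties]\label{lem:closure}
A holomorphic function of $y$ alone is admissible. If $h(\sigma,y)$ and $Y(\sigma,y')$ are admissible, then so are $\partial_yh$ and $h(\sigma,Y(\sigma,y'))$. If $h$ is scalar and admissible, and if $\partial_{y_j}h\neq0$, then the local solution $y_j=Y(\sigma,y')$ of $h=0$ is admissible.
\end{lemma}

\begin{proof}
The first assertion is trivial. A probe does not depend on $y$, so the assertion for $\partial_yh$ follows from Cauchy's estimates. By the chain rule,
\begin{equation}\label{E:chain}
\partial_I\big(h(\sigma,Y)\big)=(\partial_Ih)(\sigma,Y)+(\partial_yh)(\sigma,Y)\,\partial_IY+\cdots.
\end{equation}
Each omitted term is a product of a derivative $\partial_{I_0}\partial_y^\alpha h$, where $I_0\subsetneq I$, and one or more factors $\partial_{I'}Y$, where $\emptyset\neq I'\subsetneq I$. Hence it is $O(\mu^{-\infty})$. The formula for $\partial_{\rho+\rho'}$ consists of the two displayed terms alone. This proves \eqref{E:adm1} and \eqref{E:adm2} for the composition.

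For an implicit function, the left side of \eqref{E:chain} vanishes. We solve for $\partial_IY$, and we obtain \eqref{E:adm1} by induction on the size of $I$, and then \eqref{E:adm2}.
\end{proof}

In particular, $D$, $N$, and $\Phi(N)$ are admissible.

\subsection{Propagation of identities}

Throughout the subsection, $h$ is admissible on a convex open set $\Omega\subset\cS$ which meets $\cE$. We say that $h$ vanishes on a subspace if it vanishes on the intersection of that subspace with $\Omega$.

\begin{lemma}[Adjoining outputs]\label{lem:adjoin}
Let $h$ vanish on a complex subspace $\cN\supset\cE$. Consider a family of probes whose inputs and remainders lie in $\cN$, and let $\cN'$ be spanned by $\cN$ and their outputs. If $\cN'\subset\cW$ for each of these probes, then $h$ vanishes on $\cN'$.
\end{lemma}

\begin{proof}
We restrict all functions to $\Omega\cap\cN'$. We call a function $j$-flat if its derivatives of order at most $j$ vanish on $\Omega\cap\cN$. By hypothesis, $h$ is $0$-flat.

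Suppose that $h$ is $j$-flat. Differentiation along $\cN$ preserves this property. Hence $\partial_{\tau_1}\cdots\partial_{\tau_m}h$ is $j$-flat. So is $\partial_{\rho'(\sigma)}h$, by the Leibniz rule, since $\rho'$ and its derivatives take values in $\cN$. By \eqref{E:adm2} and Cauchy's estimates on finite dimensional subspaces, $\partial_\rho h$ is $j$-flat. Thus every first derivative of $h$ is $j$-flat, and $h$ is $(j+1)$-flat.

Therefore the Taylor series of $h$ vanishes at a point of the convex set $\Omega\cap\cN'$, and $h$ vanishes on that set.
\end{proof}

\begin{theorem}[Propagation of identities]\label{thm:vanish}
If $h$ vanishes on $\cE$, then it vanishes on $\cS$.
\end{theorem}

\begin{proof}
By holomorphy, $h$ vanishes on the complexification of $\cE$. We raise the degree by repeated use of Lemma~\ref{lem:adjoin}.

\emph{Degree zero.} The matrices $e\odot e$, for rational unit vectors $e$, span $\Sy$. We use (P0) with $\chi=\kappa^j\chi_0(x)$ and $\chi'=\kappa$, for $j=1,2,\dots$ in turn. It follows that $h$ vanishes on all elements of $\cS_0$ which are polynomials in $\kappa$ without constant term. These are dense in $\cS_0$ by Runge's theorem. Hence $h$ vanishes on $\cS_0$.

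\emph{Degree one.} We claim that the maps $u\mapsto(b\cdot u)\,b\odot c$, where $b\perp c$, span $\GG$. If $C\in\GG$ is orthogonal to all of them, then the quadratic vector $(Cb)b$ is parallel to $b$ for every $b$. Hence $(Cb)b=\theta(b)b$ for a linear form $\theta$. The trilinear form
\[
(b,b',c)\mapsto c\cdot\big(Cb-\theta(b)\big)b'
\]
is then antisymmetric in $(b,b')$ and symmetric in $(b',c)$, so it vanishes. Since $Cb$ is traceless, $C=0$, as claimed. By density, the pairs $b=e_1-e_2$, $c=e_3$ from rational bases suffice. Therefore (P1) shows that $h$ vanishes on $\cS_1$.

\emph{One quadratic stress.} Fix a rational basis, and let $X_0=e_2\odot e_2$. By (P2), $h$ vanishes on $\cS_1+\cR\,u_3^2X_0$.

\emph{All degrees.} Consider the spaces $\cV$ of polynomial stresses with constant coefficients and degree at most $d$, which contain $u_3^2X_0$ and all affine stresses, and for which $h$ vanishes on $\cR\otimes\cV$. Choose a maximal one. By (P3), $\cV$ is closed under \eqref{def:bracket} whenever the degrees add up to at most $d+1$. This holds for rational $e$, and by continuity for all $e$. Note that
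\begin{equation}\label{E:raise}
\{\alpha,(e\cdot u)^j\,e\odot b\}_e=(e\cdot u)^j\,(b\cdot\partial_u)\alpha\qquad\text{for $b\perp e$}.
\end{equation}
For $j=1$, these operators span $\mathfrak{sl}_3$, acting on the variable $u$ and not on the matrix. The homogeneous polynomials of a given degree form an irreducible representation of $\mathfrak{sl}_3$. Hence, if $\cV$ contains $pX$ for a matrix $X$ and one nonzero homogeneous polynomial $p$, then it does so for all $p$ of that degree.

In particular, $pX_0\in\cV$ for all quadratic forms $p$. For $X\in\Sy$ and $c\in\R^3$,
\[
\{pX_0,(c\cdot u)X\}_e=p'X_0-\big(c\cdot P_e(X_0e)\big)pX,
\]
where $p'$ is a quadratic form. We may choose $e$ and $c$ so that the last coefficient is nonzero. Hence $\cV$ contains all quadratic stresses. Lastly, \eqref{E:raise} for $j=2$ raises the degree by one, and by induction $\cR\otimes\cV=\cS$.
\end{proof}

\subsection{Continuation of zeros}

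Theorem~\ref{thm:vanish} extends to equations with unknowns, whether or not their solutions are isolated.

\begin{corollary}[Continuation of zeros]\label{cor:lift}
Let $h$ be real and admissible on an open set of $\cS\times\CC^q$. For all $\sigma_0\in\cE$ outside a meager set, the following holds. If $y_0\in\R^q$ and $h(\sigma_0,y_0)=0$, then there is a real admissible function $y(\sigma)$, on a neighborhood of $\sigma_0$ in $\cS$, such that
\[
y(\sigma_0)=y_0\quad\text{and}\quad h(\sigma,y(\sigma))=0.
\]
\end{corollary}

\begin{proof}
We argue by induction on $q$. Since $\cE\times\R^q$ is second countable, we may assume that the domain is a product of two convex open sets. If $h$ vanishes on $\cE\times\R^q$, then we take $y(\sigma)=y_0$ and use Theorem~\ref{thm:vanish}.

Otherwise there are a component $h_1$ and a real $y_1$ such that $h_1(\cdot,y_1)$ is not identically zero on $\cE$. Its zero set is nowhere dense in $\cE$, by analyticity, and we discard it. This settles the case $q=0$.

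Let $q\geq1$. For the remaining $\sigma_0$, the function $h_1(\sigma_0,\cdot)$ has finite order at each zero. Thus every zero of $h$ satisfies
\[
\partial_y^\alpha h_1=0\quad\text{and}\quad\partial_{y_j}\partial_y^\alpha h_1\neq0
\]
for some $\alpha$ and $j$. These points are covered by countably many graphs $y_j=Y(\sigma,y')$, where $y'\in\CC^{q-1}$. By Lemma~\ref{lem:closure}, $Y$ is real and admissible, and so is the restriction of $h$ to the graph. We apply the induction hypothesis to each restriction, and we compose the resulting $y'(\sigma)$ with $Y$.
\end{proof}

\section{Generic forces}\label{sec:generic}

Fix a mean velocity $U\in\R^3$. In a reduction of Section~\ref{ss:LS}, we form $D$ and $N$, and then we substitute $V=\sqrt\kappa\,U$. A \emph{sheet} is a real admissible map $\sigma\mapsto(\kappa,a)$, on a neighborhood of a real point of $\cS$, along which $g=0$. It provides solutions $u(\sigma)$ of \eqref{E:steady}. We require in addition that $u(\sigma)$ have no period in $\Lambda_0\setminus\Lambda$, which is an open condition. We will show that neither (S1) nor (S2) can hold at all real points of a sheet.

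\subsection{Variations along a sheet}\label{ss:variation}

We call a real $\sigma$ \emph{analytic} if its coefficients are trigonometric polynomials in $x$. Such points are dense among real points. The Stokes system is elliptic in the sense of Douglis and Nirenberg, and smooth solutions of analytic systems of this kind are real analytic \cite{Morrey}. Hence, at an analytic $\sigma$, the flow $u$ and the solutions of $Lv=0$ are real analytic in $x$. In particular,
\[
O=\{x\in\T_\Lambda:\ \text{the vectors $u(x+\gamma)$, $\gamma\in\Lambda_0/\Lambda$, are distinct}\}
\]
is open and dense.

For $x\in O$ and $v\in\R^3$, let
\[
\omega(x,v)=\prod_{\gamma\neq0}\frac{|v-u(x+\gamma)|^2}{|u(x)-u(x+\gamma)|^2}.
\]
For $\Theta\in C_c^\infty(O,\Sy)$ and $A\in\cA:=C_c^\infty(O,\GG)$, let
\begin{equation}\label{def:tau}
\tau(x,v)=\sum_{\gamma\in\Lambda_0/\Lambda}\omega(x+\gamma,v)\Big(\Theta(x+\gamma)+A(x+\gamma)\big(v-u(x+\gamma)\big)\Big).
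\end{equation}
This is $\Lambda_0$-periodic in $x$, and it has degree at most $2J-1$ in $v$. Hence $\tau\in\cS$. The terms with $\gamma\neq0$ vanish to the second order at $v=u(x)$. Therefore
\[
\tau(x,u(x))=\Theta(x),\qquad\text{and}\qquad\partial_u\tau(x,u(x))=A(x)\quad\text{if $\Theta=0$}.
\]

Let a dot denote the derivative along the sheet in the direction \eqref{def:tau}. We differentiate \eqref{E:steady}, and we use $\av u=\sqrt\kappa\,U$, to find
\begin{equation}\label{E:udot}
L_0(\dot u-\av{\dot u})+P\dv\Theta+\dot\kappa\,G=0,
\end{equation}
where $G$ is a smooth field which does not depend on $\tau$. If $\Theta=0$, then
\begin{equation}\label{E:Bdot}
\dot B=A+\partial_u^2\Sigma[\dot u,\cdot\,]+\dot\kappa\,\partial_\kappa\partial_u\sigma.
\end{equation}

\subsection{Sheets of nondegenerate flows}

For a nondegenerate flow, let $\cK=-L_0^{-1}P\dv$. Differentiating $Lv_V=0$ and \eqref{def:Gamma}, we arrive at
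\begin{equation}\label{E:vdot}
\dot v_V=\cK(\dot Bv_V)\quad\text{and}\quad\dot\Gamma V=\av{(1+B\cK)(\dot Bv_V)}.
\end{equation}

\begin{lemma}[Pointwise independence]\label{lem:rank}
On a sheet of nondegenerate flows, there is an analytic $\sigma$ for which $V\mapsto v_V(x)$ is invertible for a dense set of $x$.
\end{lemma}

\begin{proof}
Consider the largest rank of $V\mapsto v_V(x)$, over all $x$ and all real $\sigma$ in the sheet. It is attained on an open set. Hence it is attained at an analytic $\sigma$, for all $x$ in a ball of $O$. If it is three, then we are done, because the determinant is analytic in $x$. Suppose that it is smaller.

The kernels $W(x)=\{V:v_V(x)=0\}$ form a nonzero smooth bundle over the ball. Suppose that $\nabla v_V(x)=0$ whenever $V\in W(x)$. Differentiating $v_{V(x)}(x)=0$ then shows that the derivatives of a section of $W$ are sections of $W$. Hence $W$ is constant, and $v_V$ vanishes on the ball for some $V\neq0$. This is impossible, since $v_V$ is analytic and has mean $V$.

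Therefore there are $x_0\in O$ and $V,c\in\R^3$ such that
\[
v_V(x_0)=0\quad\text{and}\quad b:=\nabla(c\cdot v_V)(x_0)\neq0.
\]
Let $\eta\neq0$ be orthogonal to $v_{V'}(x_0)$ for all $V'$. Since the rank cannot increase along the sheet,
\begin{equation}\label{E:eta}
\eta\cdot\dot v_V(x_0)=0
\end{equation}
for each real direction $\tau$, and by linearity for each complex one.

We take $\Theta=0$ and $Av=e^{i\mu k\cdot x}\chi(x)(c\cdot v)X$. Here $k$ belongs to a rational orthonormal basis, $X\in\Sy$, and $\chi\in C_c^\infty(O)$ equals one near $x_0$. Since $e^{i\mu k\cdot x}$ is $\Lambda_0$-periodic, \eqref{def:tau} is $e^{i\mu k\cdot x}$ times a fixed element of $\cS$. The sheet is admissible, so $\dot\kappa=O(\mu^{-\infty})$ by \eqref{E:decay}. By \eqref{E:udot} and \eqref{E:Bdot}, $\dot B=A+O(\mu^{-\infty})$ in $C^\infty$.

Since $c\cdot v_V$ vanishes at $x_0$, \eqref{E:vdot} and Lemma~\ref{lem:WKB} give
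\[
\dot v_V(x_0)=-i\mu^{-2}e^{i\mu k\cdot x_0}(b\cdot\nabla_k)K(k)X+O(\mu^{-3}),
\]
where $K(k)X=-i|k|^{-2}P_k(Xk)$. By \eqref{E:eta}, density, and homogeneity, $\eta\cdot K(k)X$ is constant on each line parallel to $b$ which misses the origin. It tends to zero at infinity, so it vanishes. But $P_k(Xk)$ ranges over $k^\perp$ as $X$ varies. Hence $\eta=0$, a contradiction.
\end{proof}

\begin{lemma}[Exclusion of (S1)]\label{lem:S1}
Condition {\rm(S1)} cannot hold at all real points of a sheet.
\end{lemma}

\begin{proof}
Suppose that it does, so that $\Gamma(\sigma)\in\overline\cH$ for all real $\sigma$. Take $\sigma$ from Lemma~\ref{lem:rank}, and let $v_1,v_2,v_3$ be the fields $v_V$ for the standard basis. We claim that
\begin{equation}\label{E:onto}
\cA\to\GG,\qquad A\mapsto\big(V\mapsto\av{(1+B\cK)(Av_V)}\big),
\end{equation}
is onto.

Let $(C_1,C_2,C_3)\in\Sy^3$ annihilate the range, and let $Z_j=(1+B\cK)^TC_j$. These fields are smooth, and $\av{Z_j}=C_j$ because $\cK$ annihilates constants. Since $A$ is arbitrary, $\sum_jZ_j\otimes v_j=0$ on $O$. By Lemma~\ref{lem:rank}, $Z_j=0$. Hence $C_j=0$, as claimed.

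Let $\Theta=0$. The condition $\dot\kappa=0$ defines a subspace of $\cA$ of codimension at most one. On it, $\dot u=0$ by \eqref{E:udot}, and $\dot B=A$ by \eqref{E:Bdot}, so that $\dot\Gamma$ is given by \eqref{E:onto}. Thus the derivative of $\sigma\mapsto\Gamma$ has rank at least $14$, and $\overline\cH$ contains a manifold of dimension $14$. This contradicts Lemma~\ref{lem:H}.
\end{proof}

\subsection{Sheets of degenerate flows}

\begin{lemma}[Exclusion of (S2)]\label{lem:S2}
Condition {\rm(S2)} cannot hold at all real points of a sheet.
\end{lemma}

\begin{proof}
Suppose that it does, and fix an analytic $\sigma$. If $L_0^Tz=0$, then \eqref{E:udot} gives
\[
\av{Sz:\Theta}=\dot\kappa\,\av{z\cdot G}.
\]
If $\av{z\cdot G}=0$, then $Sz=0$ on $O$, whence $z=0$. Therefore the cokernel of $L_0$ has dimension one, and $\dot\kappa=0$ whenever $\Theta=0$. Let $z$ span the cokernel.

The kernel of $L_0$ has dimension exactly one at all nearby real points of the sheet. Hence $\phi$, $E$, and $\ell$ in \eqref{def:El} may be chosen to depend analytically on $\sigma$. Since $N=0$, Lemma~\ref{lem:DN} shows that $E$ or $\ell$ vanishes identically near our point.

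Let $\Theta=0$. By \eqref{E:udot}, $\dot u$ is a multiple of $\phi$. Hence $\dot u=0$ for $A$ in a subspace $\cA'\subset\cA$ of codimension at most one, and there $\dot B=A$. We differentiate $L\phi=0$ and pair with $z$, to find
\begin{equation}\label{E:first}
\av{Sz:A\phi}=0\qquad\text{for $A\in\cA'$}.
\end{equation}
It suffices to produce a second such condition which is independent of \eqref{E:first} on $\cA$.

Suppose that $\ell$ vanishes identically. Then $\ker L$ has constant dimension four, and there is an analytic family of solutions of $Lv=0$ with nonzero mean. As before, $\av{Sz:Av}=0$ on $\cA'$. A nontrivial combination of $\phi$ and $v$ is analytic and nonzero, so it is nonzero on a dense set. Hence $Sz\otimes\phi$ and $Sz\otimes v$ are linearly independent on $O$.

Suppose that $E$ vanishes identically, and let $0\neq C\in\Sy$. The functional $\psi\mapsto\av{C:B\psi}$ annihilates $\ker L_0$. Thus it equals $\av{z'\cdot L_0\psi}$ for a smooth, divergence free $z'$. We differentiate $\av{C:B\phi}=0$ and use $L_0\dot\phi=-P\dv(A\phi)$, to find
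\[
\av{(C+Sz'):A\phi}=0\qquad\text{for $A\in\cA'$}.
\]
The field $C+Sz'$ has nonzero mean, whereas $Sz$ is nonzero with zero mean. Moreover, $\phi$ is nonzero on a dense set. Hence this condition too is independent of \eqref{E:first}.
\end{proof}

\subsection{Instability of all periodic steady flows}

We are ready for the main result, which we state in the original variables.

\begin{theorem}[Generic instability]\label{thm:main}
For any $U\in\R^3$, there is a residual set of forces $f\in\cF$ with the following property. For every $\nu>0$, every smooth steady solution of \eqref{E:NS} in $\R^3$ which is periodic with respect to some lattice of rank three, and which has mean $U$, is modulationally unstable.
\end{theorem}

\begin{proof}
For $f$ in an open dense set, the Fourier coefficients at the three coordinate vectors are nonzero, so that the group of periods of $f$ is exactly $\Lambda_0$. A period of a steady solution $u$ is a period of $\operatorname{curl}f$, and hence of $f$. Thus the periods of $u$ form a sublattice $\Lambda\subset\Lambda_0$ of finite index. The pressure gradient has zero mean, so $u$ solves \eqref{E:steady} on $\T_\Lambda$ after the rescaling.

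There are countably many such lattices. For each of them, the set of triples $(\sigma,\kappa,u)\in\cE\times(0,\infty)\times H^2$ which solve \eqref{E:steady} is second countable. Hence it is covered by countably many reductions of Section~\ref{ss:LS}. In each reduction, we apply Corollary~\ref{cor:lift} to
\[
h=(g,\Phi(N))\quad\text{and}\quad h=(g,D,N),
\]
where $y=(\kappa,a)$ and $V=\sqrt\kappa\,U$. Both are admissible by Lemmas~\ref{lem:probes} and \ref{lem:closure}. The union of the exceptional sets is meager in $\cE$.

Let $\sigma_0=\kappa F$ lie outside this union. Suppose that, for some value of $\kappa$, a solution with mean $\sqrt\kappa\,U$ and with period lattice exactly $\Lambda$ is not modulationally unstable. By Theorem~\ref{thm:index}, it satisfies (S1) or (S2). Corollary~\ref{cor:lift} then yields a sheet through it, on which the same condition holds at all real points, after we shrink the neighborhood. This contradicts Lemma~\ref{lem:S1} or Lemma~\ref{lem:S2}.

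Thus the forces for which the assertion fails have a meager preimage under $F\mapsto-P\dv F$. This map has a continuous linear right inverse, so the preimage is the product of that set of forces and a Fr\'echet space. By the Kuratowski--Ulam theorem \cite[Chapter~15]{Oxtoby}, the set of forces is meager.
\end{proof}

Friedlander, Pavlovi\'c and Shvydkoy \cite{FPS} proved the following for a smooth steady flow on a torus. If the linearized operator has spectrum in the open right half plane, then the flow is nonlinearly unstable in $L^2$, among solutions which are continuous in time with values in $L^4$. That is, for some $\epsilon_0>0$ there are perturbations in $L^4$, arbitrarily small in $L^2$, for which the solution either ceases to exist in this class or leaves the $\epsilon_0$-neighborhood of the flow in $L^2$.

\begin{corollary}[Nonlinear instability]\label{cor:nonlinear}
Let $f$ and $u$ be as in Theorem~\ref{thm:main}, and let $J$ be the index in $\Lambda_0$ of the period lattice of $u$. Then $u$ is nonlinearly unstable in $L^2(\R^3/m\Lambda_0)$ for every sufficiently large multiple $m$ of $J$.
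\end{corollary}

\begin{proof}
The determinants in Sections~\ref{ss:nondeg} and \ref{ss:deg} are holomorphic and not identically zero in $\lambda$, and they are continuous in $\xi\neq0$. By Rouch\'e's theorem, growing Bloch modes exist for all $\xi$ in an open set. For large $m$, that set meets $m^{-1}\Z^3$. Since $m\Lambda_0\subset\Lambda$, the corresponding mode is $m\Lambda_0$-periodic, and the result of \cite{FPS} applies.
\end{proof}

\appendix

\section{Response to rapidly oscillating stresses}\label{sec:probes}

We prove Lemma~\ref{lem:probes}. The parameters $(\sigma,\kappa,V,a)$ range over a compact set, and all estimates are uniform there.

\subsection*{The solution operator}

For $k\neq0$ and $X\in\Sy$, let
\[
K(k)X=-i|k|^{-2}P_k(Xk).
\]
This is the symbol of $\cK_0=\Delta^{-1}QP\dv$ for $|k|>R$. The solution of $-\Delta v+QP\dv(Bv+\Theta)=0$ with $v=Qv$ is $v=\cK\Theta$, where
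\[
\cK=(1-\cK_0B)^{-1}\cK_0.
\]
By elliptic regularity, $\cK$ and its transpose are bounded on $H^s$ for each $s\geq0$. For a nondegenerate flow we may take $R=0$, and then $\cK$ is the operator in \eqref{E:vdot}.

\begin{lemma}[High frequency expansion]\label{lem:WKB}
Let $k\neq0$ and $\mu k\in\Z^3$. For $\Theta$ in a bounded subset of $C^\infty(\T_\Lambda)$,
\begin{multline*}
e^{-i\mu k\cdot x}\cK(e^{i\mu k\cdot x}\Theta)=\mu^{-1}K(k)\Theta\\
+\mu^{-2}\Big(K(k)BK(k)\Theta-i\sum_j\partial_{k_j}K(k)\,\partial_{x_j}\Theta\Big)+O(\mu^{-3})
\end{multline*}
in $C^\infty$, as $\mu\to\infty$.
\end{lemma}

\begin{proof}
After the conjugation, $\cK_0$ multiplies the Fourier mode with wave vector $k'$ by $K(\mu k+k')$, or by zero if $|\mu k+k'|\leq R$. The modes of $\Theta$ with $|k'|\geq\mu|k|/2$ contribute $O(\mu^{-\infty})$. For the others, we use Taylor's formula and the homogeneity of $K$. This proves the expansion for $\cK_0$, without the term in $B$.

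Next, $\cK=\sum_{j<n}\cK_0(B\cK_0)^j+\cK(B\cK_0)^n$ for any $n$. The $j$-th term of the sum is $O(\mu^{-j-1})$ in $C^\infty$ after the conjugation. The last term is $O(\mu^{2s-n})$ in $H^s$, and we take $n$ large.
\end{proof}

\subsection*{Reduction to local stresses}

Fix a probe, and let $w_I=\partial_Iw$. By the chain rule,
\[
\partial_I\Sigma=Bw_I+\Theta_I,
\]
where $\Theta_I$ involves only derivatives of $w$ of lower order. Specifically, $\Theta_j=\tau_j$ and
\begin{equation}\label{E:Theta2}
\Theta_{jl}=w_j\odot w_l+\partial_u^2\sigma[w_j,w_l]+\partial_u\tau_j[w_l]+\partial_u\tau_l[w_j],
\end{equation}
where the stresses are evaluated at $u(x)$. In (P1), $\sigma$ is affine and the inputs do not depend on $u$, whence
\begin{equation}\label{E:Theta3}
\Theta_{123}=w_1\odot w_{23}+w_2\odot w_{13}+w_3\odot w_{12}.
\end{equation}

Differentiating the equation for $w$, we find $w_I=\cK\Theta_I$. Hence
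\[
\partial_I\Sigma=(1+B\cK)\Theta_I\quad\text{and, likewise,}\quad\partial_{\rho+\rho'}\Sigma=(1+B\cK)(\rho+\rho').
\]
Up to a term independent of $\sigma$, each component of $g$ and $r$ is the pairing of $\Sigma$ with a trigonometric polynomial. Its derivatives are therefore the pairings of $\Theta_I$ and of $\rho+\rho'$ with one and the same smooth field, which does not depend on $\mu$.

Let $I$ be a nonempty proper subset. By Lemma~\ref{lem:WKB}, $\Theta_I$ is $e^{i\mu k\cdot x}$ for some $k\neq0$, times an amplitude which is bounded in $C^\infty$ by a fixed power of $\mu$. Integration by parts proves \eqref{E:adm1}. For \eqref{E:adm2}, it suffices to show that
\begin{equation}\label{E:goal}
\Theta_{1\cdots m}=\rho+\rho'+O(\mu^{-1}).
\end{equation}

\subsection*{The probes (P0) and (P3)}

Note that $K(\pm e_1)X=\mp iP_{e_1}(Xe_1)$. In (P0),
\[
w_1=e^{i\mu x_1}\big(-i\chi e_2+O(\mu^{-1})\big)\quad\text{and}\quad w_2=e^{-i\mu x_1}\big(i\chi'e_2+O(\mu^{-1})\big).
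\]
Only the first term of \eqref{E:Theta2} is present, and \eqref{E:goal} follows. In (P3),
\begin{align*}
w_1&=e^{i\mu x_1}\big(-iP_{e_1}(\alpha e_1)+O(\mu^{-1})\big),\\
w_2&=\mu^{-1}e^{-i\mu x_1}\big(iP_{e_1}(\beta e_1)+O(\mu^{-1})\big).
\end{align*}
The first two terms of \eqref{E:Theta2} are $O(\mu^{-1})$, and the last two give $i\{\alpha,\beta\}_{e_1}+O(\mu^{-1})$.

\subsection*{The probe (P2)}

The leading amplitudes of $w_1$ and $w_2$ are $-i\chi u_3e_2$ and $iu_3e_2$. Hence the first term of \eqref{E:Theta2} is $\rho+O(\mu^{-1})$. The second is $O(\mu^{-1})$, because the quadratic part of $\sigma$ depends on $u_3$ alone.

The last two terms involve $\mu\,e_3\cdot w_1$ and $\mu\,e_3\cdot w_2$, so we need the second term in Lemma~\ref{lem:WKB}. In the coordinates of the basis,
\[
e_3\cdot K(k)(e_1\odot e_2)=2ik_1k_2k_3/|k|^4.
\]
This vanishes at $k=\pm e_1$, together with its gradient. Therefore the derivatives of the amplitude do not contribute. Moreover,
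\[
e_3\cdot K(\pm e_1)BK(\pm e_1)(e_1\odot e_2)=-e_3\cdot(Be_2)e_1=-e_3\cdot(\partial_{u_2}\sigma)e_1=:-c,
\]
since $e_3\cdot(u\odot e_2)e_1=0$. For $\sigma\in\cW$, the function $c$ does not depend on $u$. It belongs to $\cR$, and it is linear in $\sigma$. Thus \eqref{E:goal} holds with
\[
\rho'=-2c\chi u_3\,e_1\odot e_2\in\cS_1.
\]

\subsection*{The probe (P1)}

The inputs are $\tau_j=i\mu\chi_je^{i\mu k^j\cdot x}k^j\odot b^j$, where $\chi_1=\chi_2=1$, $\chi_3=\mu^2\chi$, and
\[
(k^1,k^2,k^3)=(e_1,e_2,-e_1-e_2),\qquad (b^1,b^2,b^3)=(e_2,e_1,e_3).
\]
For $b\perp k$, note that
\[
K(k)(k\odot b)=-ib\quad\text{and}\quad K(k)(u\odot b)=-i|k|^{-2}(k\cdot u)b.
\]

Since $\sigma$ is affine, $Bv=u\odot v+\partial_u\sigma[v]$, where $\partial_u\sigma$ does not depend on $u$. Neither do the leading amplitudes below. By Lemma~\ref{lem:WKB}, each application of $\cK$ at the frequency $\mu k$ therefore multiplies the amplitude by
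\[
\mu^{-1}\Big(1-\frac{i\,k\cdot u}{\mu|k|^2}\Big)K(k),
\]
up to two kinds of error. The first has relative order $\mu^{-1}$, and it is built from $\chi$, $\nabla\chi$, and $\partial_u\sigma$, without $u$. The second has relative order $\mu^{-2}$. We write $\simeq$ for equality up to such errors, and we suppress the exponentials.

Let $\varepsilon_j=-i(k^j\cdot u)/(\mu|k^j|^2)$. For $\{j,l,n\}=\{1,2,3\}$, we have $k^j+k^l=-k^n$, so that
\[
w_j\simeq(1+\varepsilon_j)\chi_jb^j\quad\text{and}\quad
w_{jl}\simeq\mu^{-1}(1+\varepsilon_j+\varepsilon_l-\varepsilon_n)\chi_j\chi_l\,K(-k^n)(b^j\odot b^l).
\]
Here the relative order for $w_{jl}$ refers to the prefactor $\mu^{-1}\chi_j\chi_l$. A direct calculation gives
\[
K(-k^3)(b^1\odot b^2)=0\quad\text{and}\quad K(-k^2)(b^1\odot b^3)=K(-k^1)(b^2\odot b^3)=ie_3.
\]
Substituting into \eqref{E:Theta3}, we arrive at
\[
\Theta_{123}\simeq i\mu\chi\big((1+\varepsilon_1+\varepsilon_3)\,e_1\odot e_3+(1+\varepsilon_2+\varepsilon_3)\,e_2\odot e_3\big).
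\]
Since
\[
\varepsilon_1+\varepsilon_3=-(\varepsilon_2+\varepsilon_3)=-\frac{i(u_1-u_2)}{2\mu},
\]
the part which contains $u$ is $\frac12\chi(u_1-u_2)(e_1-e_2)\odot e_3=\rho$.

Let $\rho'$ be the sum of $i\mu\chi(e_1+e_2)\odot e_3$ and the errors of the first kind. The latter are linear in $\nabla\chi$ and $\chi\,\partial_u\sigma$, with constant coefficients. Hence $\rho'\in\cS_0$, and it is affine in $\sigma$. The errors of the second kind are $O(\mu^{-1})$. This proves \eqref{E:goal}, and with it Lemma~\ref{lem:probes}.

\begin{thebibliography}{CDMV25}

\bibitem[AS05]{AS} A.~A. Agrachev and A.~V. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. \textbf{7} (2005), 108--152.

\bibitem[Arn91]{Arnold} V.~I. Arnold, \emph{Kolmogorov's hydrodynamic attractors}, Proc. Roy. Soc. London Ser. A \textbf{434} (1991), 19--22.

\bibitem[AM60]{AM} V.~I. Arnold and L.~D. Meshalkin, \emph{A. N. Kolmogorov's seminar on selected problems of analysis (1958/1959)}, Uspekhi Mat. Nauk \textbf{15} (1960), 247--250.

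\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BJR19]{BJR} P.~Brunovsk\'y, R.~Joly, and G.~Raugel, \emph{Generic transversality of heteroclinic and homoclinic orbits for scalar parabolic equations}, arXiv:1906.07667.

\bibitem[CAB16]{CAB} A.~Cameron, A.~Alexakis, and M.-\'E. Brachet, \emph{Large-scale instabilities of helical flows}, arXiv:1605.03092.

\bibitem[CDMV25]{CDMV} M.~Colombo, M.~Dolce, R.~Montalto, and P.~Ventura, \emph{Long-wave instability of periodic shear flows for the 2D Navier--Stokes equations}, arXiv:2509.18070.

\bibitem[DF91]{DF} B.~Dubrulle and U.~Frisch, \emph{Eddy viscosity of parity-invariant flow}, Phys. Rev. A \textbf{43} (1991), 5355--5364.

\bibitem[FT77]{FT} C.~Foias and R.~Temam, \emph{Structure of the set of stationary solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{30} (1977), 149--164.

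\bibitem[FPS06]{FPS} S.~Friedlander, N.~Pavlovi\'c, and R.~Shvydkoy, \emph{Nonlinear instability for the Navier--Stokes equations}, Comm. Math. Phys. \textbf{264} (2006), 335--347.

\bibitem[FSS87]{FSS} U.~Frisch, Z.~S. She, and P.~L. Sulem, \emph{Large-scale flow driven by the anisotropic kinetic alpha effect}, Phys. D \textbf{28} (1987), 382--392.

\bibitem[HP16]{HP} V.~M. Hur and A.~K. Pandey, \emph{Modulational instability in a full-dispersion shallow water model}, arXiv:1608.04685.

\bibitem[Lax82]{Lax} P.~D. Lax, \emph{The multiplicity of eigenvalues}, Bull. Amer. Math. Soc. \textbf{6} (1982), 213--214.

\bibitem[MS61]{MS} L.~D. Meshalkin and Ya.~G. Sinai, \emph{Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. \textbf{25} (1961), 1700--1705.

\bibitem[Mor58]{Morrey} C.~B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. \textbf{80} (1958), 198--218.

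\bibitem[Oxt80]{Oxtoby} J.~C. Oxtoby, \emph{Measure and category}, second ed., Springer, 1980.

\bibitem[Rob70]{Roberts} G.~O. Roberts, \emph{Spatially periodic dynamos}, Philos. Trans. Roy. Soc. London Ser. A \textbf{266} (1970), 535--558.

\bibitem[Zhe11]{Zheligovsky} V.~Zheligovsky, \emph{Large-scale perturbations of magnetohydrodynamic regimes}, Lecture Notes in Physics, vol. 829, Springer, 2011.

\end{thebibliography}

\end{document}
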